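\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Unramified cusp forms on classical groups\\ and birationally rigid orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The failure of the naive Ramanujan conjecture for a cuspidal representation of a classical group is measured by a nilpotent orbit of the dual group, the orbit of Arthur's $\mathrm{SL}(2)$. We determine which orbits occur for representations that are unramified at every place, the archimedean places included. They are exactly the birationally rigid orbits. No other orbit occurs over any number field, and all of these occur over a suitable totally real field.

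It follows that the exponents of an unramified cusp form are smaller than $\sqrt{N/3}$, where $N$ is the degree of its standard $L$-function, and that this bound is sharp up to an additive constant. We also prove that the adjoint $L$-function of such a form is holomorphic at $s=1$, whether or not the form is tempered. Both results come from central zeros of $L$-functions of pairs.
\end{abstract}

\tableofcontents

\section{Notation}

Let $k$ be a number field and $G$ one of the split groups $\Sp(2n)$, $\SO(2n+1)$ or $\SO(2n)$, with $n\ge2$ in the last case. The standard representation of the dual group $\hat G$ has dimension $N=2n+1$, $2n$ or $2n$ respectively. Put $r_G=\Sym^2$ for $\SO(2n+1)$ and $r_G=\wedge^2$ otherwise.

Let $K_v$ be $G(\mathcal O_v)$ for $v$ finite and a maximal compact subgroup of $G(k_v)$ for $v$ archimedean. An automorphic form is \emph{unramified} if it is invariant under $\prod_vK_v$, and a representation is unramified if it contains such a non-zero vector. An irreducible unramified representation has a Satake parameter at \emph{every} place $v$. We view it as a multiset of $N$ characters $|\ |_v^z$, and call the numbers $\operatorname{Re}z$ the exponents. The same terms are used for general linear groups.

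The letter $\rho$ denotes a unitary cuspidal representation of some $\GL(d_\rho)$, with central character $\omega_\rho$, and $\nu=|\det|$. All $L$-functions are complete. A self-dual $\rho$ is orthogonal or symplectic according as $L(\rho,\Sym^2,s)$ or $L(\rho,\wedge^2,s)$ has a pole at $s=1$. Put
\[
\rho[b]=\rho\nu^{(b-1)/2}\boxplus\rho\nu^{(b-3)/2}\boxplus\dots\boxplus\rho\nu^{-(b-1)/2}.
\]
A \emph{discrete parameter} for $G$ is an isobaric sum $\psi=\boxplus_i\rho_i[b_i]$ of degree $N$ such that:
\begin{itemize}
\item the $\rho_i$ are self-dual and the pairs $(\rho_i,b_i)$ are distinct;
\item $b_i$ is even exactly when $L(\rho_i,r_G,s)$ has a pole at $s=1$;
\item $\prod_i\omega_{\rho_i}^{b_i}=1$.
\end{itemize}
We call $\psi$ unramified if all the $\rho_i$ are. Repeating each $b_i$ exactly $d_{\rho_i}$ times gives a partition of $N$, hence a nilpotent orbit in the Lie algebra of $\hat G$. If $\psi$ is the parameter of $\pi$, this orbit is the \emph{type} of $\pi$.

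A partition is \emph{without gaps} if $b-1$ is a part whenever $b\geq2$ is a part. For $\SO(2n)$, a partition with only even parts labels two orbits. Such a partition has a gap, so this ambiguity will not matter.

\section{Introduction}

Cusp forms on classical groups need not be tempered \cite{HPS,PS}, and Arthur's classification \cite{Ar} says that the defect is measured by the type. The classification concerns the whole discrete spectrum, however. To know the correct form of the Ramanujan conjecture for cusp forms, one must also know which types are cuspidal. With arbitrary ramification the exponents can grow linearly with $N$; for upper bounds see \cite{JL}.

In \cite{M11b}, M{\oe}glin compares the $L$-function of pairs defined by the local Langlands parameters of $\pi$ with the one defined by its Arthur parameter, and relates their poles to those of Eisenstein series. Her comparison shows two ways in which a pole can disappear. One is local and happens at a bad place. The other is global: a Rankin--Selberg $L$-function vanishes at its centre. For an unramified representation only the second is available. We show that it leads to a complete answer, which can be stated in terms of the geometry of nilpotent orbits.

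Let $\hat P=\hat L\hat U$ be a proper parabolic subgroup of $\hat G$ and $O_L$ a nilpotent orbit of $\hat L$. The natural map from $\hat G\times_{\hat P}(\overline{O}_L+\operatorname{Lie}\hat U)$ to $\operatorname{Lie}\hat G$ has as image the closure of an orbit $O$. If the map is birational onto $\overline O$, one says that $O$ is birationally induced. An orbit that is not birationally induced is \emph{birationally rigid}. We shall use the following description (\cite{Na}; see also \cite[\S7.6]{LMM}):
\begin{quote}
an orbit of $\hat G$ is birationally rigid if and only if its partition is without gaps and, when $G=\SO(2n)$, is not of the form $(2,\dots,2,1,1)$.
\end{quote}

\begin{thm}\label{main}
(i) Over any number field, the type of an unramified cuspidal representation of $G$ is birationally rigid.

(ii) There is a totally real number field, depending only on $N$, over which every birationally rigid orbit is the type of an unramified cuspidal representation of $G$.
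\end{thm}

For $\GL(N)$ the only birationally rigid orbit is $\{0\}$. So the theorem extends to classical groups the fact that cusp forms on $\GL(N)$ have trivial type. It also gives the true size of the exponents.

\begin{cor}\label{bound}
At every place, the exponents of an unramified cuspidal representation of $G$ are smaller than $\sqrt{N/3}$. Over the field of Theorem \ref{main}(ii), some unramified cuspidal representation has an exponent at least $\sqrt{N/3}-3/2$ at every place.
\end{cor}

Our second theorem concerns the adjoint $L$-function. For a non-tempered parameter it is a product of shifted $L$-functions, many of which have a pole at $s=1$. For the trivial representation the pole has order $2n$. For cusp forms, central zeros cancel all these poles.

\begin{thm}\label{adjoint}
If $\pi$ is an unramified cuspidal representation of $G$ over any number field, then $L(\pi,\Ad,s)$ is holomorphic at $s=1$.
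\end{thm}

The idea that a central zero turns a residual representation into a cuspidal one goes back to Piatetski-Shapiro's work on the Saito--Kurokawa lift \cite{PS}. M{\oe}glin developed it for classical groups in \cite{M08,M11a}. Section \ref{zeros} follows her ideas, and the argument of \S\ref{necessary} is that of the last section of \cite{M11b}. We give full proofs because our archimedean components do not satisfy the cohomological hypothesis of \cite{M11a}. The construction starts from Fr\"ohlich's quaternion fields with root number $-1$ \cite{Fr}. What is new, to our knowledge, is the identification of the cuspidal types with the birationally rigid orbits, the realization of all of them, the sharp bound, and Theorem \ref{adjoint}. At the opposite end of the discrete spectrum, the unramified residues of Eisenstein series induced from the trivial character of a Borel subgroup are governed by the distinguished orbits \cite{KO}. For the role of nilpotent orbits in the unramified spectrum over function fields, see \cite{GLR}.

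Three questions are left open. We do not know whether a non-zero type occurs over $\mathbb Q$; by Corollary \ref{fixed} this is a question about central zeros. We expect Theorem \ref{main} to hold for the split exceptional groups. We also expect Theorem \ref{adjoint} to hold for all cuspidal representations, with local factors defined by Langlands parameters as in \cite{M11b}. We have no proof of either expectation.

\section{$L$-functions of unramified representations}

\subsection{The results that we use}\label{used}

For self-dual $\rho$ and $\rho'$, the function $L(\rho\times\rho',s)$ is holomorphic except for simple poles at $0$ and $1$ when $\rho\simeq\rho'$. Its zeros lie in $0<\operatorname{Re}s<1$. At the integers, $L(\rho,\Sym^2,s)$ and $L(\rho,\wedge^2,s)$ are finite and non-zero, except that one of the two has simple poles at $0$ and $1$. An isobaric sum is determined by almost all of its Satake parameters, and the exponents of $\rho$ lie in $]-1/2,1/2[$. For these facts see \cite{JS,Sh,MW89,LRS}.

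Suppose that $\rho$ and $\rho'$ are unramified, with $\rho$ orthogonal and $\rho'$ symplectic. The root number of the pair is the value on the different of the character $\omega_\rho^{d_{\rho'}}\omega_{\rho'}^{d_\rho}$. This character is trivial, since $d_{\rho'}$ is even and $\omega_{\rho'}=1$. Hence
\begin{equation}\label{even}
\epsilon(\rho\times\rho',1/2)=1,\qquad\text{and}\qquad \ord_{s=1/2}L(\rho\times\rho',s)\ \text{ is even.}
\end{equation}

We need two consequences of Arthur's classification \cite{Ar}, whose remaining prerequisites are supplied by \cite{AGIKMS} and \cite{HD}.

\medskip
(A1) \emph{Every irreducible square-integrable automorphic representation of $G$ has a discrete parameter with the same Satake parameters at almost all places.}

(A2) \emph{Every unramified discrete parameter is the parameter of an unramified square-integrable automorphic representation of $G$.}
\medskip

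The first is part of \cite[Theorem 1.5.2]{Ar}. For the second, choose an additive character whose conductor is the square of an ideal, which is possible by Hecke's theorem on the class of the different. For the corresponding Whittaker datum, the spherical representation occurs in each local packet with the trivial character \cite[Theorem 1.5.1, Proposition 7.4.1]{Ar}. Arthur's character $\varepsilon_\psi$ is trivial by \eqref{even}, so the multiplicity formula applies.

\subsection{Comparison at all places}

\begin{lem}\label{everywhere}
Let $\pi$ be an irreducible unramified square-integrable representation with parameter $\psi$. Then $\psi$ is unramified, and $\pi$ and $\psi$ have the same Satake parameter at every place.
\end{lem}

By passing to the cuspidal support we may assume that $\pi$ is cuspidal. Fix a finite place $w$. The transfer constructed by Cai, Friedberg and Kaplan \cite[Introduction and \S2]{CFK} is an automorphic representation $\Pi$ of $\GL(N)$ such that $\Pi_v$ is the local transfer of $\pi_v$ for all $v\ne w$, archimedean or not. It is a subquotient of the representation induced from the cuspidal terms $\rho_i\nu^x$ of $\psi$. For $v\neq w$ this induced representation therefore has a spherical subquotient. So each $\rho_{i,v}$ is spherical and the Satake parameters agree. A second choice of $w$ finishes the proof.

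\medskip
Let $\pi$ be as in the lemma, with $\psi=\boxplus\rho_i[b_i]$, and let $\rho$ be unramified. The standard intertwining operator on the representation induced from $\rho\nu^s\otimes\pi$ multiplies the spherical vector by a scalar. By the lemma and the formula of Gindikin--Karpelevich and Langlands \cite{La}, this scalar is, up to an entire function without zeros,
\begin{equation}\label{c}
c(\rho\times\pi,s)=\frac{L(\rho,r_G,2s)}{L(\rho,r_G,2s+1)}\ \prod_i\frac{L(\rho\times\rho_i,\,s-(b_i-1)/2)}{L(\rho\times\rho_i,\,s+(b_i+1)/2)} .
\end{equation}
When $G=\SO(2n)$ and $d_\rho$ is odd, the operator also conjugates $\pi$ by an outer automorphism. This does not change $\psi$, and we suppress it.

\section{Cuspidality and central zeros}\label{zeros}

Consider the following condition on $\psi=\boxplus\rho_i[b_i]$:
\begin{itemize}
\item[(Z)] for each $i$ with $b_i\geq2$ there is a $j$ with $b_j=b_i-1$ and $L(\rho_i\times\rho_j,1/2)=0$.
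\end{itemize}

\subsection{The necessary condition}\label{necessary}

\begin{prop}\label{nec}
The parameter of an unramified cuspidal representation $\pi$ satisfies {\rm(Z)}.
\end{prop}

Suppose that (Z) fails for the term $\rho[b]$, and put $y=(b-1)/2\ge1/2$. At $s=y$ the denominators in \eqref{c} are finite. The numerators are evaluated at points of $\frac12\mathbb Z$, and $L(\rho,r_G,2s)$ at an integer. So a numerator can vanish only if it is a central value $L(\rho\times\rho_j,1/2)$ with $b_j=b-1$, and we have excluded this. The factor coming from $\rho[b]$ itself is $L(\rho\times\rho,s-y)$, which has a pole.

Thus the Eisenstein series induced from $\rho\nu^s\otimes\pi$ has a pole at $y$. Since $\pi$ is cuspidal, the residue is square-integrable \cite[IV.3.11]{MW}. By (A1), $\psi\boxplus\rho\nu^y\boxplus\rho\nu^{-y}$ is a discrete parameter.

In a discrete parameter, the multiplicity of $\rho\nu^y$ minus that of $\rho\nu^{y+1}$ is the multiplicity of $\rho[2y+1]$, which is at most $1$. Here the difference is $2$. This contradiction proves the proposition.

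\medskip
We can now prove Theorem \ref{main}(i). By (Z) the partition is without gaps. Suppose that $G=\SO(2n)$ and that the partition is $(2,\dots,2,1,1)$. The terms with $b_i=1$ are orthogonal, have total degree $2$, and the product of their central characters is trivial. If they are two quadratic characters, these are equal, which is not allowed. If there is one term, it is a cuspidal representation of $\GL(2)$ with trivial central character, hence symplectic. So this partition does not occur, and the type is birationally rigid.

\subsection{A converse}

\begin{prop}\label{suff}
Let $\psi$ be an unramified discrete parameter satisfying {\rm(Z)}. Assume one of the following:
\begin{itemize}
\item[(a)] the $\rho_i$ are pairwise distinct;
\item[(b)] $G=\SO(2n)$ and $\psi=1[3]\boxplus1[1]\boxplus\bigl(\boxplus_i\tau_i[b_i]\bigr)$, where the $\tau_i$ are distinct representations of $\GL(2)$ and $b_i\in\{2,4\}$.
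\end{itemize}
Then every unramified square-integrable representation with parameter $\psi$ is cuspidal.
\end{prop}

The proof occupies the next three subsections. We first describe the constant terms of a hypothetical non-cuspidal form. We then build an Eisenstein series from one of them, and compute its inner product with the form.

\subsection{Constant terms}\label{words}

A cuspidal component of an automorphic form belongs, up to polynomial factors, to a representation
\[
\sigma_1\nu^{x_1}\otimes\dots\otimes\sigma_m\nu^{x_m}\otimes\sigma
\]
of a standard Levi subgroup $\GL(d_1)\times\dots\times\GL(d_m)\times G_0$. Here the $\sigma_j$ and $\sigma$ are unitary cuspidal and the $x_j$ are real. We call $(\sigma_1\nu^{x_1},\dots,\sigma_m\nu^{x_m})$ a \emph{word} of the form, and $d_1x_1+\dots+d_jx_j$ its $j$-th \emph{partial sum}. For $\SO(2n)$ we treat a factor $\SO(2)$ as $\GL(1)$, and we include the words of the conjugate form under the outer automorphism. With this convention, Langlands' criterion \cite[I.4.11]{MW} says that a form is square-integrable if and only if all partial sums of all its words are negative.

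We shall use an exchange rule:
\begin{itemize}
\item[(E)] if a word of a form has consecutive entries $\sigma'\nu^{x'},\sigma''\nu^{x''}$ with $x'<x''$ and $\sigma''\nu^{x''}\not\simeq\sigma'\nu^{x'+1}$, then exchanging them gives another word of the form.
\end{itemize}
To see this, take the constant term in which the two blocks are merged, and isolate by Hecke operators the part with the given cuspidal support on each factor. If the exchanged word were absent, we would obtain a non-cuspidal form on the merged block that is square-integrable modulo the centre. The description of the residual spectrum of $\GL$ in \cite{MW89} then forces $\sigma''\nu^{x''}\simeq\sigma'\nu^{x'+1}$.

Suppose that Proposition \ref{suff} is false. Then there is a cuspidal support $\mathfrak X$, on a proper Levi subgroup and giving rise to $\psi$, for which the space $\mathcal A$ of unramified square-integrable forms with support $\mathfrak X$ is non-zero. For $\SO(2n)$ we take $\mathfrak X$ stable under the outer automorphism. For any word of $\mathcal A$,
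\[
\psi=\psi_\sigma\boxplus\bigl(\boxplus_j(\sigma_j\nu^{x_j}\boxplus\sigma_j\nu^{-x_j})\bigr),
\]
where $\psi_\sigma$ is the parameter of the unramified cuspidal representation $\sigma$. In particular $x_j\in\frac12\mathbb Z$. There are two situations.

\emph{The regular situation.} The $2m$ representations $\sigma_j\nu^{\pm x_j}$ are distinct, so no $x_j$ is zero. This always holds in case (a), since the cuspidal terms of $\psi$ are then distinct. It holds in case (b) when $\psi_\sigma$ contains $1[3]\boxplus1[1]$.

\emph{The singular situation.} We are in case (b), and $\psi_\sigma$ does not contain $1[3]\boxplus 1[1]$. Being discrete, $\psi_\sigma$ then contains no power of $\nu$ on $\GL(1)$. Its partition has only even parts, so $G_0$ is trivial by Proposition \ref{nec}. Each word has exactly two entries on $\GL(1)$, namely $\nu^0$ and one of $\nu^{\pm1}$. The other entries and their duals are distinct.

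\begin{lem}\label{negative}
(i) No word of $\mathcal A$ has an entry with positive exponent. In the singular situation $\nu^{-1}$ precedes $\nu^0$ in every word, and if some word begins with $\nu^{-1}$, then some word begins with $(\nu^{-1},\nu^0)$.

(ii) An unramified automorphic form with support $\mathfrak X$, whose words have no positive exponent, belongs to $\mathcal A$.
\end{lem}

(i) Let $e$ be the first entry of a word with exponent $\ge0$, if there is one. By Langlands' criterion it cannot be moved to the front. So by (E) it is preceded by $e\nu^{-1}$, and its exponent is $0$ or $1/2$. The value $1/2$ is excluded by distinctness. Hence we are in the singular situation, $e=\nu^0$, and $\nu^{-1}$ precedes it.

Now let $e'$ be the first entry with positive exponent, if there is one. In the same way it is preceded by $e'\nu^{-1}$, so its exponent is $1/2$, or $e'=\nu^1$. The first is excluded by distinctness, and the second because $\nu^{-1}$ already occurs. Finally, (E) moves $\nu^0$ to the left until it is next to $\nu^{-1}$.

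(ii) By Langlands' criterion we only need to exclude words beginning with $\nu^0$. Such a word would give, through the constant term, a non-zero form on $\SO(2n-2)$ all of whose exponents are negative. That form is square-integrable, and its parameter contains the characters $\nu^{\pm1}$ but not $\nu^0$. This contradicts (A1).

\subsection{An Eisenstein series}

Let $\mu>0$ be the least value of $d_\rho y$, where $\rho\nu^{-y}$ runs over the first entries of the words of $\mathcal A$. By Lemma \ref{negative},
\begin{equation}\label{mu}
\text{all partial sums of all words of $\mathcal A$ are at most $-\mu$.}
\end{equation}
We choose a discrete representation $\delta$ of a group $\GL(d)$, and a number $y$ with $dy=\mu$, as follows.
\begin{itemize}
\item If we are in the singular situation and the minimum is attained only by $\nu^{-1}$, let $\delta$ be the trivial representation of $\GL(2)$ and $y=1/2$.
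\item Otherwise let $\delta\nu^{-y}$ be a first entry attaining the minimum, different from $\nu^{-1}$ in the singular situation.
\end{itemize}
Let $P$ be the standard parabolic subgroup with Levi factor $\GL(d)\times G'$, and $\varphi_\delta$ the spherical vector of $\delta$.

For $F\in\mathcal A$, consider the part of the constant term $F_P$ that has on $\GL(d)$ the cuspidal support of $\delta\nu^{-y}$. It has the form
\[
\varphi_\delta\nu^{-y}\otimes F',\qquad F'\ \text{square-integrable on }G'.
\]
Indeed, by Lemma \ref{negative}(i) and Langlands' criterion it is a polynomial in $\log\nu$ with coefficients of this form. The Casimir operator acts semisimply on square-integrable forms. Its eigenvalue on the representation induced from $\delta\nu^s$ and a fixed representation of $G'$ has non-zero derivative at $s=\pm y$. Hence the polynomial is constant.

By the choice of $\delta$ there is $\varphi\in\mathcal A$ with $\varphi'\ne0$. In the representation generated by $\varphi'$, choose an irreducible summand $\pi'$ with a spherical vector $f$ such that
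\begin{equation}\label{nonzero}
\langle f,\varphi'\rangle\neq0 .
\end{equation}
If $\delta$ is cuspidal, it occurs in only one term $\delta[b]$ of $\psi$. Then (A1) forces $y=(b-1)/2$, and the parameter of $\pi'$ is obtained by replacing $\delta[b]$ with $\delta[b-2]$. If $\delta$ is not cuspidal, the parameter of $\pi'$ is $\boxplus\tau_i[b_i]$.

Let $E(s)$ be the unramified Eisenstein series attached to $\varphi_\delta\nu^s\otimes f$. For its meromorphic continuation and its constant terms, see \cite{BL}.

\begin{lem}\label{residue}
The series $E(s)$ has at most a simple pole at $s=y$. Its residue $R$ belongs to $\mathcal A$, and $R'=0$.
\end{lem}

Suppose first that $\delta$ is cuspidal. The words of $E(s)$ are obtained by inserting $\delta\nu^s$ or $\delta\nu^{-s}$ into a word of $f$. If $\delta$ is not cuspidal, one inserts instead one of the ordered pairs
\[
(\nu^{s-\frac12},\nu^{s+\frac12}),\quad(\nu^{s-\frac12},\nu^{-s-\frac12}),\quad(\nu^{-s-\frac12},\nu^{s-\frac12}),\quad(\nu^{-s-\frac12},\nu^{-s+\frac12}).
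\]
A positive exponent at $s=y$ arises only from $\delta\nu^s$ or from the first pair.

The corresponding terms involve only the factors
\[
L(\rho\times\sigma_j,u-x_j)/L(\rho\times\sigma_j,u-x_j+1)
\]
and their derivatives. There is one factor each time an inserted entry $\rho\nu^u$ passes an entry $\sigma_j\nu^{x_j}$ of the word of $f$. At $s=y$ we have $u-x_j>0$, so a pole requires $\sigma_j\simeq\rho$ and $u-x_j=1$. This is impossible when $\delta$ is not cuspidal, because the $\sigma_j$ are then among the $\tau_i$. When $\delta$ is cuspidal it requires $(y,x_j)=(1/2,-1/2)$ or $(1,0)$. The first is excluded by distinctness and the second by the choice of $\delta$.

So these terms are holomorphic at $y$. By Lemma \ref{negative}(ii), every Laurent coefficient of $E(s)$ of negative index lies in $\mathcal A$. A pole of order at least $2$ would give a non-trivial Jordan block of the Casimir operator in $\mathcal A$. Hence the pole is at most simple.

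If $\delta$ is cuspidal, $\delta\nu^{-y}$ is not an entry of a word of $f$. So $R'$ can only come from a pole of $c(\delta\times\pi',s)$ at $y$. In \eqref{c} exactly one factor has a pole there, and it is simple: the factor of $\delta[b-2]$ if $b>2$, and $L(\delta,r_G,2s)$ if $b=2$. By (Z) another factor vanishes, and no denominator does. Hence $R'=0$.

If $\delta$ is not cuspidal, $R'$ can only come from the third and fourth pairs, inserted at the front. Write $c(u)=c(1\times\pi',u)$, and let $\zeta$ be the complete zeta function of $k$. Up to holomorphic factors, the two coefficients are
\[
c(s+\tfrac12)\frac{\zeta(2s)}{\zeta(2s+1)}\qquad\text{and}\qquad c(s+\tfrac12)\frac{\zeta(2s)}{\zeta(2s+1)}\,c(s-\tfrac12).
\]
By \eqref{c}, $c(u)$ is holomorphic at $u=0$ and $u=1$. Condition (Z) for the term $1[3]$ gives an $i$ with $b_i=2$ and $L(\tau_i,1/2)=0$, so $c(1)=0$. Both coefficients are therefore holomorphic at $s=1/2$, and again $R'=0$.

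\subsection{An inner product}

\begin{lem}\label{inner}
There is a constant $C\neq0$ such that $\langle R,F\rangle=C\langle f,F'\rangle$ for all $F\in\mathcal A$.
\end{lem}

Let $s<y$ be real and close to $y$. The partial sums of the words of $E(s)$ are at most $ds$. Moreover they stay below a constant smaller than $\mu$ as $s\to y$, with one exception: the sum over the block $\GL(d)$ in the term $\varphi_\delta\nu^s\otimes f$ of $E(s)_P$.

By \eqref{mu} and the estimate of an automorphic form in terms of its cuspidal exponents \cite[I.4.1]{MW}, the integral $I(s)=\int E(s)\overline F$ over $G(k)\backslash G(\mathbb A)$ converges absolutely. It is zero, since $E(s)$ and $F$ have different Hecke eigenvalues.

Now use Arthur's inversion formula for truncation \cite[Lemma 1.5]{Ar80}:
\[
E(s)(g)=\sum_Q\ \sum_{\gamma\in Q(k)\backslash G(k)}\tau_Q\bigl(H(\gamma g)-T\bigr)\,\Lambda^{T,Q}E(s)_Q(\gamma g).
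\]
Here $Q$ runs over the standard parabolic subgroups, and $\tau_Q$ is the characteristic function of the cone spanned by the fundamental coweights of $Q$. After unfolding, $I(s)$ is a finite sum of integrals of exponential polynomials over translates of these cones. Along a fundamental coweight, the rate of growth is a positive multiple of the sum of a partial sum for $E(s)$ and a partial sum for $F$.

Set aside the contribution of the term $\varphi_\delta\nu^s\otimes f$, which occurs for $Q\subset P$. All the other integrals converge uniformly for $s$ on a small circle about $y$. The term set aside is holomorphic and does not contribute to $R$. So the residue of the sum of the other integrals is given by the inversion formula applied to $R$, and equals $\langle R,F\rangle$.

In the contribution set aside, only the part of $F_P$ with partial sum exactly $-\mu$ on $\GL(d)$ can produce a pole. By the minimality of $\mu$, this part is discrete on $\GL(d)$, and its components other than $\varphi_\delta\nu^{-y}\otimes F'$ are orthogonal to $\varphi_\delta$. Integration along the coweight of $P$ gives a simple pole, from $\int^\infty e^{d(s-y)t}\,dt$. In the residue, the sum over $Q\subset P$ is the inversion formula for the Levi factor of $P$. So the residue is a fixed non-zero multiple of $\langle\varphi_\delta,\varphi_\delta\rangle\langle f,F'\rangle$.

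Since $I(s)$ vanishes identically, the two residues add up to zero. This proves the lemma.

\medskip
Take $F=R$. As $R'=0$, we get $\langle R,R\rangle=0$, so $R=0$. Now take $F=\varphi$. We get $\langle f,\varphi'\rangle=0$, contrary to \eqref{nonzero}. Proposition \ref{suff} is proved.

\begin{cor}\label{fixed}
For a number field $k$ the following are equivalent:
\begin{itemize}
\item[(i)] for all the groups $G$, every unramified cuspidal representation over $k$ has type $\{0\}$;
\item[(ii)] $L(\rho\times\rho',1/2)\neq0$ for all unramified $\rho$ and $\rho'$ with $\rho$ orthogonal and $\rho'$ symplectic.
\end{itemize}
\end{cor}

Proposition \ref{nec} shows that (ii) implies (i). If (ii) fails for $(\rho,\rho')$, apply (A2) and Proposition \ref{suff}(a) to $\rho[2]\boxplus\rho'[1]$, which is a discrete parameter for an odd orthogonal group.

\section{Construction of cusp forms of a given type}

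\subsection{Unramified Artin representations with central zeros}

By \eqref{even}, the zeros we need cannot be forced by a sign over $k$. We force them by a sign over $\mathbb Q$ and then remove the ramification.

\begin{lem}\label{artin}
For every $h\ge1$ there are a totally real field $k$, a group $\mathcal H$ of $2^h$ unramified quadratic Hecke characters of $k$, and an unramified symplectic cuspidal representation $\tau$ of $\GL(2)$ over $k$, tempered at all places, with the following properties. The twists $\tau\otimes\eta$, for $\eta\in\mathcal H$, are distinct, and $L(\tau\otimes\eta,1/2)=0$ for all of them.
\end{lem}

By \cite{Fr} there is a Galois extension of $\mathbb Q$ with quaternion group of order $8$ whose two-dimensional representation $\theta$ has root number $-1$. Let $S$ be its set of ramified primes.

Let $\eta$ be a quadratic character that is trivial at all $p\in S$. At every other place, including infinity, $\theta_v$ has the form $\chi\oplus\chi^{-1}$. So the local root number of $\theta\otimes\eta$ there is $\chi(-1)\eta_v(-1)$. Since $\prod_v\eta_v(-1)=1$, the root number of $\theta\otimes\eta$ is still $-1$.

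Complex conjugation acts on $\theta$ by $\pm1$. After one such twist we may assume that it acts trivially, and we enlarge $S$ accordingly. Choose a group $\mathcal H$ of $2^h$ quadratic characters that are trivial at $S$ and at infinity. Then $L(\theta\otimes\eta,1/2)=0$ for all $\eta\in\mathcal H$. The twists are distinct, because a non-trivial self-twist of $\theta$ is ramified at a prime of $S$.

Let $D$ be the totally real field cut out by $\theta$ and $\mathcal H$. By \cite[Lemma 4.1.2]{CHT} there is a totally real Galois extension $k$ of $\mathbb Q$, linearly disjoint from $D$, with the same completions as $D$ at the primes ramified in $D$. Over $k$ our representations are unramified at all places, and they remain irreducible and distinct. The restriction of $\theta$ is induced from a character of a quadratic extension and has determinant $1$. So it corresponds to a cuspidal representation $\tau$ that is unramified, symplectic and tempered.

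It remains to see that the zeros persist. By the Aramata--Brauer lemma, the regular character of $\operatorname{Gal}(k/\mathbb Q)$ minus the trivial character is a non-negative rational combination of characters induced from one-dimensional ones. Hence a power of $L(\tau\otimes\eta,s)/L(\theta\otimes\eta,s)$ is a product of Artin $L$-functions of twists of $\theta$ over subfields of $k$. These twists are irreducible, two-dimensional and monomial, so their $L$-functions are entire. The quotient is therefore entire, and the lemma follows.

\subsection{End of the proof of Theorem \ref{main}}

Apply the lemma with $h=N$, and fix a birationally rigid partition. Call a part $b$ \emph{orthogonal} if it is even for $G=\SO(2n+1)$, or odd for the other groups. The remaining parts have even multiplicity.

To each orthogonal part $b$, counted with multiplicity, attach a term $\eta[b]$ with $\eta\in\mathcal H$. To each pair of equal remaining parts attach a term $(\tau\otimes\eta)[b]$, using a different twist each time. Let $\psi$ be the sum of all these terms. The partition is without gaps and all the values $L(\tau\otimes\eta,1/2)$ vanish, so $\psi$ satisfies (Z).

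We still have to choose the characters. Let $M$ be the number of orthogonal parts. For $\SO(2n+1)$ take any $M$ distinct characters. For the other groups their product must be trivial.
\begin{itemize}
\item If $M=1$, take the trivial character.
\item If $M\ge3$, take $M-1$ independent characters and their product.
\item If $M=2$, then $G=\SO(2n)$. The partition is without gaps and is not $(2,\dots,2,1,1)$, so its odd parts are $3$ and $1$, and its other parts lie in $\{2,4\}$. Take the trivial character twice.
\end{itemize}
In every case $\psi$ is an unramified discrete parameter covered by Proposition \ref{suff}, by (b) in the last case and by (a) otherwise. The representation given by (A2) is then cuspidal, and it has the required type.

\subsection{The size of the exponents}

We prove Corollary \ref{bound}. Let $B$ be the largest part of the type. All of $1,\dots,B$ are parts, and those of one parity occur at least twice. Hence
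\[
N\ge\frac{B(B+1)}2+\frac{B^2-1}4>\frac{3B^2}4 .
\]
By Lemma \ref{everywhere}, the exponents are smaller than $(B-1)/2+1/2<\sqrt{N/3}$.

The second assertion is trivial for $N\le6$. For $N\ge7$ put $B=\lfloor2\sqrt{N/3}\rfloor-1$. Take each orthogonal part $b\le B$ once and each other $b\le B$ twice. The sum is at most $3(B+1)^2/4\le N$. Completing with parts equal to $1$ gives a birationally rigid partition. The $\rho_i$ of our construction are tempered, so the resulting cusp form has the exponent $(B-1)/2\ge\sqrt{N/3}-3/2$ at every place.

\subsection{Example}

Take $G=\Sp(8)$ and the partition $(3,2,2,1,1)$ of $9$. This orbit is induced in the sense of Lusztig and Spaltenstein, from the orbit $(2,2,1)$ of the Levi subgroup $\GL(2)\times\SO(5)$, but it is birationally rigid. With independent $\eta_1,\eta_2\in\mathcal H$, the parameter
\[
\eta_1\eta_2[3]\boxplus\tau[2]\boxplus\eta_1[1]\boxplus\eta_2[1]
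\]
gives a Hilbert--Siegel--Maass cusp form for $\Sp(8,\mathcal O_k)$ that has the exponent $1$ at every place. So in Theorem \ref{main} birational rigidity cannot be replaced by rigidity.

\section{The order of the adjoint $L$-function}

Let $\pi$ be unramified and cuspidal, with parameter $\boxplus\rho_i[b_i]$. For each $\rho$ that occurs, let $\mathcal S_\rho$ be the set of the $b$ such that $\rho[b]$ is a term, and let $n_\rho=|\mathcal S_\rho|$. We call $\rho$ odd or even according to the common parity of the elements of $\mathcal S_\rho$.

\begin{prop}\label{order}
We have
\[
\ord_{s=1}L(\pi,\Ad,s)\ \ge\ \sum_ib_i-\sum_{\rho\ \mathrm{odd}}n_\rho^2-\sum_{\rho\ \mathrm{even}}n_\rho(n_\rho+1).
\]
\end{prop}

A sum of $n_\rho$ distinct positive integers is at least $n_\rho^2$ if they are odd, and at least $n_\rho(n_\rho+1)$ if they are even. So the right-hand side is non-negative, and Theorem \ref{adjoint} follows from the proposition.

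We work in the Euclidean space with orthonormal basis indexed by the $\rho$. For $m\ge1$ define a vector $x_m$ by
\[
x_m(\rho)=|\{b\in\mathcal S_\rho:\ b\ge m,\ b\equiv m\bmod2\}|.
\]
This is the multiplicity of the weight $(m-1)/2$ in $W_\rho$, the sum of the irreducible representations of $\mathrm{SL}(2)$ of dimensions $b\in\mathcal S_\rho$. Let $A$ be the symmetric matrix whose $(\rho,\rho')$ entry is $\frac12\ord_{s=1/2}L(\rho\times\rho',s)$ if $\rho$ and $\rho'$ have opposite parity, and $0$ otherwise. By \eqref{even} its entries are non-negative integers.

We first compute the order exactly. By Lemma \ref{everywhere}, $L(\pi,\Ad,s)$ is obtained by applying $r_G$ to $\bigoplus\rho\otimes W_\rho$. By \S\ref{used}, only two kinds of factors contribute at $s=1$.

\emph{Zeros.} For $\rho$ and $\rho'$ of opposite parity, the factor $L(\rho\times\rho',s-1/2)$ occurs $\sum\min(b,b')$ times, the sum being over $\mathcal S_\rho\times\mathcal S_{\rho'}$. Write $\min(b,b')$ as the number of $m\ge1$ with $m\le b$ and $m\le b'$. The total order of these zeros is then $2\sum_m\langle Ax_m,x_{m+1}\rangle$.

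\emph{Poles.} The square of $\rho$ whose $L$-function has poles is tensored with $\wedge^2W_\rho$ if $\rho$ is odd, and with $\Sym^2W_\rho$ if $\rho$ is even. Each weight $0$ or $-1$ of this representation gives a simple pole. It has no trivial summand, because $W_\rho$ is multiplicity free. So the weights $0$ and $\pm1$ have the same multiplicity, which is
\[
\sum_mx_m(\rho)x_{m+2}(\rho)+\tfrac12x_2(\rho)(x_2(\rho)+1).
\]

Put $u_m=Ax_m-x_{m+1}$. The two counts give
\begin{equation}\label{exact}
\ord_{s=1}L(\pi,\Ad,s)=2\sum_{m\ge1}\langle x_m,u_{m+1}\rangle-\sum_{\rho\ \mathrm{even}}n_\rho(n_\rho+1).
\end{equation}

Now we use cuspidality. The vector $x_m-x_{m+2}$ is the indicator function of the set of $\rho$ with $m\in\mathcal S_\rho$. So Proposition \ref{nec} says that $A(x_m-x_{m+2})\ge x_{m+1}-x_{m+3}$ in each coordinate. In other words, $u_m\ge u_{m+2}$ for all $m\geq1$. Therefore
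\begin{align*}
\sum_{m\ge1}\langle x_m,u_{m+1}\rangle
&\ge\sum_{m\ge1}m\langle x_m,u_{m+1}\rangle-\sum_{m\ge2}(m-1)\langle x_m,u_{m-1}\rangle\\
&=\sum_{m\ge1}m\bigl(\langle x_m,u_{m+1}\rangle-\langle x_{m+1},u_m\rangle\bigr)\\
&=\sum_{m\ge1}m\bigl(\|x_{m+1}\|^2-\langle x_m,x_{m+2}\rangle\bigr),
\end{align*}
where the last equality uses the symmetry of $A$. Twice the last sum equals
\[
\sum_{m\ge1}m\,\|x_m-x_{m+2}\|^2-\sum_{m\ge1}m\bigl(\|x_m\|^2-2\|x_{m+1}\|^2+\|x_{m+2}\|^2\bigr).
\]
The first of these sums is $\sum_ib_i$. The second telescopes to $\|x_1\|^2=\sum_{\rho\ \mathrm{odd}}n_\rho^2$. Substituting in \eqref{exact} proves the proposition.

\medskip
The lower bound $0$ cannot be improved by this argument. For the parameter $1[3]\boxplus\tau[2]\boxplus1[1]$ of $\SO(8)$, formula \eqref{exact} gives the order $3r-6$, where $r=\ord_{s=1/2}L(\tau,s)$. When $r=2$, the zeros cancel the six poles exactly.

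\end{document}
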